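\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mR}{\mathcal R}
\newcommand{\mL}{\mathcal L}
\newcommand{\mE}{\mathcal E}
\newcommand{\mK}{\mathcal K}
\newcommand{\Mat}{\mathbb M}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[Noncommutative Walsh--Fourier series]{The noncommutative Carleson--Hunt theorem for Walsh series fails below $L_2$: sharp maximal estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the behaviour of Walsh--Fourier series in noncommutative $L_p$ spaces for $1<p<2$. For functions with values in the $d\times d$ matrices, the maximal weak type $(p,p)$ constant of the first $2^L$ partial sums is comparable to $\min\{d,L\}^{1/p-1/2}$. Thus Sj\"olin's theorem has no noncommutative analogue for any $p<2$. The partial sums of an operator-valued $L_p$ function are $o((\log N)^{1/p-1/2})$ bilaterally almost uniformly, and this rate is exact. Over the hyperfinite factor, an Orlicz class is a class of convergence if and only if it is contained in $L_2$.
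\end{abstract}

\maketitle

\section{Introduction}

Let $r_0,r_1,\dots$ be the Rademacher functions on $[0,1)$. For $N=\sum_n\varepsilon_n2^n$ with $\varepsilon_n\in\{0,1\}$, the $N$-th Walsh function is $w_N=\prod_n r_n^{\varepsilon_n}$. The partial sums of an integrable function $f$ are
\[
S_Nf=\sum_{k<N}\widehat f(k)w_k,\qquad \widehat f(k)=\int_0^1 fw_k .
\]
Billard \cite{Bil} proved that $S_Nf\to f$ almost everywhere for $f\in L_2$, and Sj\"olin \cite{Sj} extended this to all $p>1$. These are the Walsh forms of the theorems of Carleson and Hunt.

For operator-valued functions, almost everywhere convergence is replaced by bilateral almost uniform (b.a.u.) convergence, which is governed by noncommutative maximal inequalities. Such inequalities are hardest for families of non-positive maps. Hong, Lai and Xu \cite{HLX} singled out two such families: truncated Calder\'on--Zygmund operators and Dirichlet means.

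For singular integrals, the classical endpoint theory has carried over step by step. Parcet \cite{Par} proved the weak type $(1,1)$ estimate for Lipschitz kernels by means of Cuculescu's projections \cite{Cuc}. The regularity assumption was relaxed in \cite{CCP,HLX}, and then by Lai and Xu \cite{LX}, whose paper is our starting point. Convolution kernels under H\"ormander's condition \cite{HWWX} and rough kernels \cite{CLW,HWWX2,Lai} have since been treated.

For Fourier series, the literature mostly concerns summation methods. We mention \cite{CXY} for quantum tori, \cite{HWW} for group algebras, and \cite{JLZZ} for Ces\`aro means of Vilenkin series. Each individual Dirichlet mean of a Vilenkin series is of weak type $(1,1)$ \cite{HZ}. Moreover, the theorem of Hyt\"onen and Lacey \cite{HL} applies to noncommutative $L_p$ spaces: for $1<p<\infty$, the Walsh series of an $L_p(\mM)$-valued $L_p$ function converges in the norm of $L_p(\mM)$ at almost every point. All this suggests that Sj\"olin's theorem should hold in the b.a.u.\ sense for every $p>1$. We show that it fails for every $p<2$, and we find the exact size of the failure.

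We first fix the setting. Let $\mM$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. Put $\mN=L_\infty[0,1)\bar\otimes\mM$ and $\phi=\int\otimes\tau$. For an integer $L\ge1$, let $C_p(\mM,L)$ be the least constant $C$ in
\[
\big\|(S_Nf)_{N<2^L}\big\|_{\Lambda_{p,\infty}(\mN;\ell_\infty)}\le C\|f\|_p,\qquad f\in L_p(\mN).
\]
The weak maximal norm and b.a.u.\ convergence are recalled in Appendix \ref{app}. We write $\Mat_d$ for the $d\times d$ matrices and $\mR$ for the hyperfinite $\mathrm{II}_1$ factor. Our main result is the following.

\begin{theorem}\label{T1}
Let $1<p\le2$. Then $C_p(\mM,L)\lesssim_p L^{\frac1p-\frac12}$ for every $\mM$ and $L$. Moreover, for all $d,L\ge1$,
\[
C_p(\Mat_d,L)\approx_p\min\{d,L\}^{\frac1p-\frac12}.
\]
\end{theorem}

For $d=1$ this is the weak type form of Sj\"olin's theorem. The next two results describe the partial sums of a single function.

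\begin{theorem}\label{T2}
Let $1<p<2$ and $\alpha=\frac1p-\frac12$.
\begin{enumerate}[(i)]
\item For every $\mM$, the family $\big((\log(N+2))^{-\alpha}S_N\big)_{N\ge0}$ is of weak type $(p,p)$. For every $f\in L_p(\mN)$, we have $(\log N)^{-\alpha}S_Nf\to0$ b.a.u.
\item Let $\mM=\mR$, and let $\epsilon_N>0$ tend to $0$. There is $f\in L_p(\mN)$ such that, for every nonzero projection $e\in\mN$,
\[
\limsup_{N\to\infty}\frac{\|e\,S_Nf\,e\|_\infty}{\epsilon_N(\log N)^{\alpha}}=\infty .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T3}
Let $\mM=\mR$ and let $\Phi$ be a Young function.
\begin{enumerate}[(i)]
\item If $\liminf_{t\to\infty}\Phi(t)/t^2>0$, then $S_Nf\to f$ b.a.u.\ for every $f\in L_\Phi(\mN)$.
\item If $\liminf_{t\to\infty}\Phi(t)/t^2=0$, there are $f\in L_\Phi(\mN)$ and a lacunary sequence $(N_i)$ such that $\sup_i\|e\,S_{N_i}f\,e\|_\infty=\infty$ for every nonzero projection $e\in\mN$.
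\end{enumerate}
\end{theorem}

Taking $\Phi(t)=\int_0^t s/\log(e+s)\,ds$, we obtain a function in $\bigcap_{p<2}L_p(\mN)$ whose series diverges on every nonzero projection. This is a noncommutative counterpart of Kolmogorov's example, and it occurs just below $L_2$. It differs from the failure of one-sided almost uniform convergence of martingales for $p<2$ \cite{HR}, since $L_1$-martingales do converge bilaterally. The example extends to all Vilenkin systems and to the Walsh system of $\mR$ itself; see Remark \ref{ext}. We do not decide the corresponding problem for trigonometric series; see Remark \ref{trig}.

The lower bounds come from a matrix function of rank one. Its partial sums, chosen column by column, multiply its entries by the signs of a Hadamard matrix and so turn it into a unitary. The underlying fact, that entrywise sign changes are unbounded on Schatten classes, is classical; see \cite{CPSW} for its role in the theory of Schauder decompositions. The closest negative result known to us is that of Chen and Hong \cite{CH}, who disproved a Littlewood--Paley--Rubio de Francia inequality for Schatten classes on Vilenkin systems.

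For the upper bounds we use the usual Walsh tiles, for which we refer to \cite{Thi}, and compress their coefficients by Cuculescu's projections. We then split the test functions according to their operator-valued density. Low densities are controlled by the monotonicity of $\phi\log(1+T)$, where $T$ is the sum of an energy and a density. The idea of putting two inputs into one positive matrix and following a trace function of it across scales is taken from OpenAI's work on the triangular Hilbert transform \cite{OA}, which uses $\Tr T^{3/2}$. This idea alone accounts for the case $p=2$, and hence for Theorem \ref{T3}(i). The point of the present paper is the range $p<2$. There the high densities must be estimated separately, and each density level costs the factor $\min\{d,L\}^{1/2}$.

Section \ref{S2} contains the decomposition and its three basic estimates. Section \ref{S3} reduces all the upper bounds to one testing inequality, which is proved in Section \ref{S4}. The lower bounds are proved in Section \ref{S5}. Appendix \ref{app} collects the definitions and two elementary lemmas.

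\medskip
\textbf{Notation}
\begin{itemize}
\item $E_n$: the conditional expectation onto $\mN_n$, the algebra of functions constant on dyadic intervals of length $2^{-n}$. Thus $E_n=S_{2^n}$.
\item $\omega_{n,k}$: the set of integers in $[k2^n,(k+1)2^n)$.
\item $\theta(s)=s/(1+s)$, an operator monotone function on $[0,\infty)$.
\item $\mL(T)=\phi(\log(1+T))$ for $T\ge0$.
\item $\|\cdot\|_p$: the norm of $L_p(\mN)$.
\item $A\lesssim B$: $A\le CB$ with $C$ absolute. Subscripts indicate any further dependence.
\end{itemize}

\section{Noncommutative time-frequency decomposition}\label{S2}

In this section $\tau$ is finite, $f\in\mN$ is self-adjoint, and $L\ge1$ and $\mu>0$ are fixed. The letter $\ell$ stands for $L$. When $\mM=\Mat_d$, it may stand for either $L$ or $d$.

\subsection{Cuculescu's construction}

We use the following form of the result of \cite{Cuc}; see also \cite{Par}.

\begin{lemma}[Cuculescu]\label{cuc}
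Let $h\in L_1(\mN)$ be positive. There are decreasing projections $q_n\in\mN_n$, $n\ge0$, such that
\[
q_nE_n(h)q_n\le\mu q_n,\qquad \mu\,\phi(1-q_n)\le\phi\big((1-q_n)h\big).
\]
\end{lemma}

Apply this to $h=|f|$ and put $q=q_L$. By H\"older's inequality,
\begin{equation}\label{qsize}
\phi(1-q)\le\min\big\{\mu^{-1}\|f\|_1,\ \mu^{-2}\|f\|_2^2\big\}.
\end{equation}
A \emph{test family} is a family $(g_N)_{N<2^L}$ of positive elements of $\mN$ whose sum $g=\sum_Ng_N$ satisfies $g\le q$.

\subsection{The decomposition}

Fix a test family. For $0\le n\le L$ and $0\le k<2^{L-n}$, define
\begin{gather*}
f_{n,k}=E_n(w_{k2^n}f),\qquad x_{n,k}=q_nf_{n,k}q_n,\\
g_{n,k}=\sum_{N\in\omega_{n,k}}g_N,\qquad \delta_{n,k}=E_n(g_{n,k}).
\end{gather*}
Since $E_{n+1}h=E_nh+r_nE_n(r_nh)$ and $w_{j2^{n+1}}=r_nw_{(2j+1)2^n}$, we have
\begin{equation}\label{merge}
f_{n+1,j}=f_{n,2j}+r_nf_{n,2j+1},\qquad g_{n+1,j}=g_{n,2j}+g_{n,2j+1}.
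\end{equation}
The letter $P$ runs over the pairs $(n,j)$ with $0\le n<L$ and $0\le j<2^{L-n-1}$. For such a pair, set
\[
x_P=x_{n,2j},\qquad \delta_P=\delta_{n,2j+1},\qquad \gamma_P=E_n\big(w_{j2^{n+1}}\,g_{n,2j+1}\big).
\]
We call $\delta_P$ the density of $P$.

\begin{lemma}\label{dec}
The operators $x_P$ and $\gamma_P$ are self-adjoint, $\|x_P\|_\infty\le\mu$, and $\pm\gamma_P\le\delta_P\le q_n$. Moreover,
\[
\sum_{N<2^L}\phi(g_NS_Nf)=\sum_P\phi(x_P\gamma_P).
\]
\end{lemma}

\begin{proof}
Walsh functions take the values $\pm1$. Hence $\pm f_{n,k}\le E_n|f|$ and $\pm\gamma_P\le\delta_P$. The bound on $x_P$ follows from Lemma \ref{cuc}, and $\delta_P\le q_n$ because $g\le q_n\in\mN_n$.

The set $\{0,\dots,N-1\}$ is the disjoint union of the blocks $\omega_{n,2j}$ for which $N\in\omega_{n,2j+1}$. The part of $f$ with frequencies in $\omega_{n,2j}$ is $w_{j2^{n+1}}f_{n,2j}$. So the left side of the identity equals $\sum_P\phi(f_{n,2j}\gamma_P)$. Finally, $\gamma_P=q_n\gamma_Pq_n$.
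\end{proof}

The decomposition has the following three properties. Only the last one depends on $\ell$.

\begin{lemma}\label{three}
For all $\sigma,\kappa>0$,
\begin{enumerate}[(i)]
\item $\displaystyle\sum_P\phi\big(\theta(x_P^2/\sigma^2)\,\theta(\delta_P/\kappa)\big)\le\sigma^{-2}\|f\|_2^2+\kappa^{-1}\|g\|_1$;
\item $\displaystyle\sum_P\big\|(\kappa+\delta_P)^{-1/2}\gamma_P(\kappa+\delta_P)^{-1/2}\big\|_2^2\le8\kappa^{-1}\|g\|_1$;
\item $\displaystyle\sum_P\big\|x_P\,\chi_{(\kappa,\infty)}(\delta_P)\big\|_2^2\le9\ell\mu^2\kappa^{-1}\|g\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) and (ii) we use only that $(q_n)$ is decreasing and adapted, and that $0\le g_N=qg_Nq$. So we may replace $f$ by $f/\sigma$ and $g_N$ by $g_N/\kappa$, and assume $\sigma=\kappa=1$.

(i) Put $T_{n,k}=x_{n,k}^2+\delta_{n,k}$ and $\mE_n=\sum_k\mL(T_{n,k})$. Fix $P=(n,j)$ and let
\[
x'=x_{n,2j}+r_nx_{n,2j+1},\qquad T'=(x')^2+\delta_{n+1,j}.
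\]
By \eqref{merge}, $x_{n+1,j}=q_{n+1}x'q_{n+1}$ and $E_nT'=T_{n,2j}+T_{n,2j+1}$. Since $\delta_{n+1,j}$ is supported in $q_{n+1}$, we also have $T_{n+1,j}\le q_{n+1}T'q_{n+1}$. Lemma \ref{log}(ii) and (iii) give
\begin{align*}
\mL(T_{n+1,j})&\le\mL(T')\le\mL(T_{n,2j}+T_{n,2j+1})\\
&\le\mL(T_{n,2j})+\mL(T_{n,2j+1})-\phi\big(\theta(T_{n,2j})\theta(T_{n,2j+1})\big).
\end{align*}
By operator monotonicity, $\theta(T_{n,2j})\ge\theta(x_P^2)$ and $\theta(T_{n,2j+1})\ge\theta(\delta_P)$. Summing over $P$, we see that the left side of (i) is at most $\mE_0-\mE_L$. By Bessel's inequality,
\[
\mE_0-\mE_L\le\sum_k\phi(T_{0,k})\le\|f\|_2^2+\|g\|_1 .
\]

(ii) For $\varepsilon=\pm1$, let $G^\varepsilon_{n,k}=(1+\varepsilon w_{k2^n})g_{n,k}\ge0$, and put
\begin{gather*}
\Delta^\varepsilon_{n,k}=E_nG^\varepsilon_{n,k},\qquad D^\varepsilon_{n,k}=E_n(r_nG^\varepsilon_{n,k}),\\
Z^\varepsilon_{n,k}=(1+\Delta^\varepsilon_{n,k})^{-1/2}D^\varepsilon_{n,k}(1+\Delta^\varepsilon_{n,k})^{-1/2}.
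\end{gather*}
Then $E_{n+1}G^\varepsilon_{n,k}=\Delta^\varepsilon_{n,k}+r_nD^\varepsilon_{n,k}$. We apply Lemma \ref{log}(i) and average over the two values of $r_n$. Omitting the indices, we get
\[
\mL(E_{n+1}G)=\mL(\Delta)+\tfrac12\phi\big(\log(1-Z^2)\big)\le\mL(\Delta)-\tfrac12\|Z\|_2^2 .
\]
Next, \eqref{merge} shows that pointwise
\[
\Delta^\varepsilon_{n+1,j}=E_{n+1}G^{\varepsilon}_{n,2j}+E_{n+1}G^{\varepsilon r_n}_{n,2j+1}.
\]
At each point, $\varepsilon\mapsto\varepsilon r_n$ permutes the two signs. Also, $\mL$ is subadditive by Lemma \ref{log}(iii). Hence $\mE'_n=\sum_{k,\varepsilon}\mL(\Delta^\varepsilon_{n,k})$ satisfies
\[
\mE'_{n+1}\le\sum_{k,\varepsilon}\mL(E_{n+1}G^\varepsilon_{n,k})\le\mE'_n-\tfrac12\sum_{k,\varepsilon}\|Z^\varepsilon_{n,k}\|_2^2 .
\]
Since $\mE_0'\le2\|g\|_1$, we obtain $\sum_{n<L}\sum_{k,\varepsilon}\|Z^\varepsilon_{n,k}\|_2^2\le4\|g\|_1$.

Now $2\gamma_P=D^{+1}_{n,2j+1}-D^{-1}_{n,2j+1}$. From $\Delta^\varepsilon_{n,2j+1}\le2\delta_P$ we get $(1+\delta_P)^{-1}\le2(1+\Delta^\varepsilon_{n,2j+1})^{-1}$. Therefore
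\[
\big\|(1+\delta_P)^{-1/2}\gamma_P(1+\delta_P)^{-1/2}\big\|_2^2\le2\sum_\varepsilon\|Z^\varepsilon_{n,2j+1}\|_2^2,
\]
and (ii) follows.

(iii) First let $\ell=L$. Each term is at most $\mu^2\kappa^{-1}\phi(\delta_P)$. For each of the $L$ values of $n$, we have $\sum_j\phi(\delta_{n,2j+1})\le\|g\|_1$. This gives the claim.

Now let $\mM=\Mat_d$ and $\ell=d$. By homogeneity we may take $\tau=\Tr$. A \emph{tile} is a set $I\times\omega_{n,k}$, where $I$ is a dyadic interval of length $2^{-n}$. Call it \emph{heavy} if $\Tr\delta_{n,k}>\kappa$ on $I$. Write $I\times\omega\le I'\times\omega'$ if $I\subset I'$ and $\omega'\subset\omega$. Tiles that intersect are comparable. So the maximal heavy tiles $R=I_R\times\omega_R$ are pairwise disjoint, and
\begin{equation}\label{count}
\kappa\sum_R|I_R|\le\sum_R\int_{I_R}\sum_{N\in\omega_R}\Tr g_N\le\|g\|_1 .
\end{equation}
For each $R$, write $|I_R|=2^{-n_R}$, choose $N_R\in\omega_R$, and put $h_R=w_{N_R}f$.

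Suppose that $\chi_{(\kappa,\infty)}(\delta_P)$ is nonzero at a point $t$, where $P=(n,j)$. Then the tile $I\times\omega_{n,2j+1}$ with $t\in I$ is heavy. So for some $R$ we have $t\in I_R$, $n\ge n_R$ and $N_R\in\omega_{n,2j+1}$. The last condition determines $j$ from $n$ and $R$. It also implies that $f_{n,2j}=\pm(E_{n+1}-E_n)h_R$ pointwise. Thus the left side of (iii) is at most
\begin{equation}\label{trees}
\sum_R\sum_{n=n_R}^{L-1}\int_{I_R}\big\|q_n(E_{n+1}h_R-E_nh_R)q_n\big\|_{\HS}^2 .
\end{equation}

Fix $R$, and let $y_n=q_n(E_nh_R)q_n$ and $y'_{n+1}=q_n(E_{n+1}h_R)q_n$. Then $\|y_n\|_\infty\le\mu$. Since $E_{n+1}|f|\le2E_n|f|$, we also have $\|y_{n+1}'\|_\infty\le2\mu$. By orthogonality, the $n$-th term in \eqref{trees} equals
\[
\int_{I_R}\big(\|y'_{n+1}\|_{\HS}^2-\|y_n\|_{\HS}^2\big).
\]
As $y_{n+1}=q_{n+1}y'_{n+1}q_{n+1}$, we have pointwise
\[
\|y'_{n+1}\|_{\HS}^2-\|y_{n+1}\|_{\HS}^2\le2\|(q_n-q_{n+1})y'_{n+1}\|_{\HS}^2\le8\mu^2\Tr(q_n-q_{n+1}).
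\]
The sum over $n$ therefore telescopes, and it is at most
\[
\int_{I_R}\big(\|y_L\|_{\HS}^2+8\mu^2d\big)\le9d\mu^2|I_R|.
\]
Together with \eqref{count}, this proves (iii).
\end{proof}

\section{Two reductions}\label{S3}

We first reduce the upper bounds in Theorems \ref{T1}--\ref{T3} to a modular estimate, and then reduce that estimate to an inequality for test families. Put
\[
\psi(s)=\begin{cases}s^2,&0\le s\le1,\\ s(1+\log_2s)^3,&s>1.\end{cases}
\]

\begin{proposition}\label{mod}
Let $\tau$ be finite, let $f\in\mN$ be self-adjoint, and let $L$ and $\ell$ be as in Section \ref{S2}. There is a projection $e\in\mN$ such that
\[
\max_{N<2^L}\|e\,S_Nf\,e\|_\infty\lesssim1,\qquad \phi(e^\perp)\lesssim\ell\,\phi\big(\psi(|f|/\sqrt\ell)\big).
\]
\end{proposition}

\textbf{Step 1.} We show that Proposition \ref{mod} implies the upper bounds in Theorem \ref{T1}, as well as Theorems \ref{T2}(i) and \ref{T3}(i).

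Let $\mathcal D$ be the set of self-adjoint Walsh polynomials whose coefficients lie in $\pi\mM\pi$ for some projection $\pi$ of finite trace. The proposition applies to every $f\in\mathcal D$. Indeed, we work in $\pi\mM\pi$ and add $1-\pi$ to the resulting projection. When $\mM=\Mat_d$, we take $\pi=1$.

For $1<p\le2$ we have $\psi(s)\lesssim_ps^p$, so that $\phi(e^\perp)\lesssim_p\ell^{1-p/2}\|f\|_p^p$. By homogeneity, $(S_N)_{N<2^L}$ is of weak type $(p,p)$ on $\mathcal D$ with constant $O_p(\ell^{1/p-1/2})$. For $p=2$ this bound does not depend on $L$. A polynomial has only finitely many distinct partial sums, so the bound then holds for the whole family $(S_N)_{N\ge0}$.

Let now $1<p<2$ and $\alpha=\frac1p-\frac12$. For each $j\ge0$, apply the proposition to $2^{-j\alpha}f$ with $\ell=L=2^j$. Let $e$ be the infimum of the resulting projections. Then $\|e\,S_Nf\,e\|_\infty\lesssim(\log(N+2))^\alpha$ for all $N$, and
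\[
\phi(e^\perp)\lesssim\phi\Big(\sum_{j\ge0}2^j\psi(2^{-j/p}|f|)\Big)\lesssim_p\|f\|_p^p .
\]
For the last inequality, let $t>0$ and $s_j=2^{-j/p}t$. Then
\[
\sum_j2^j\psi(s_j)=t^p\sum_js_j^{-p}\psi(s_j)\lesssim_pt^p,
\]
because $s^{-p}\psi(s)$ decays like a power of $s$ at both $0$ and $\infty$.

It remains to pass from $\mathcal D$ to $L_p(\mN)$. Let $(T_N)$ be one of the families just considered, and let $C$ be its weak type constant on $\mathcal D$. Taking real and imaginary parts, we may assume that $f\in L_p(\mN)$ is self-adjoint. Write $f=\sum_{i\ge1}h_i$ with $h_i\in\mathcal D$ and $\|h_i\|_p\lesssim4^{-i}\|f\|_p$. Given $\lambda>0$, choose projections $e_i$ with
\[
\sup_N\|e_i\,T_Nh_i\,e_i\|_\infty\le2^{-i}\lambda,\qquad \phi(e_i^\perp)\lesssim\big(2^{-i}C\|f\|_p/\lambda\big)^p,
\]
and let $e=\bigwedge_ie_i$. Then $\phi(e^\perp)\lesssim(C\|f\|_p/\lambda)^p$. The series $\sum_ie\,T_Nh_i\,e$ converges to $e\,T_Nf\,e$ in $L_p$. It also converges in operator norm, uniformly in $N$, and its sum has norm at most $\lambda$. This proves the weak type estimates on $L_p(\mN)$.

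The uniform convergence allows us to let $N\to\infty$ term by term, and $\phi(e^\perp)$ is small when $\lambda$ is large. Since $S_Nh_i=h_i$ for large $N$, we obtain the convergence in Theorem \ref{T2}(i). We also obtain $S_Nf\to f$ b.a.u.\ for every $f\in L_2(\mN)$. Theorem \ref{T3}(i) follows, because its hypothesis gives $L_\Phi(\mN)\subset L_2(\mN)$.

\medskip
\textbf{Step 2.} We show that Proposition \ref{mod} follows from the next result.

\begin{theorem}\label{test}
There is an absolute constant $C_0$ with the following property. In the setting of Section \ref{S2}, let $m\ge0$ be an integer and $\mu=(1+m\sqrt\ell)^{-1}$. Then every test family satisfies
\[
\Big|\sum_{N<2^L}\phi(g_NS_Nf)\Big|\le C_0\big(4^{-m}\|f\|_2^2+\|g\|_1\big).
\]
\end{theorem}

Assume this theorem, and let $f\ne0$. For either sign and every test family,
\[
\sum_N\phi\big(g_N(\pm q\,S_Nf\,q-C_0q)\big)\le C_04^{-m}\|f\|_2^2 .
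\]
We apply Lemma \ref{dual} in $q\mN q$, once for each sign, and add the two majorants. This gives a positive $v\in L_1(q\mN q)$ such that
\[
\pm q\,S_Nf\,q\le C_0q+v\quad(N<2^L),\qquad \phi(v)\lesssim4^{-m}\|f\|_2^2 .
\]
Let $e=q\,\chi_{[0,1]}(v)$. Then $\|e\,S_Nf\,e\|_\infty\le C_0+1$ for $N<2^L$. By \eqref{qsize} and Chebyshev's inequality,
\begin{equation}\label{two}
\phi(e^\perp)\lesssim\begin{cases}\|f\|_2^2,&m=0,\\ 4^{-m}\|f\|_2^2+m\sqrt\ell\,\|f\|_1,&m\ge1.\end{cases}
\end{equation}

Now split $f$ into a finite sum $\sum_{m\ge0}f^{(m)}$, where
\[
f^{(0)}=f\chi_{[0,\sqrt\ell]}(|f|),\qquad f^{(m)}=f\chi_{(2^{m-1}\sqrt\ell,\,2^m\sqrt\ell]}(|f|)\quad(m\ge1).
\]
Apply \eqref{two} to $f^{(0)}$ with parameter $0$, and to $m^2f^{(m)}$ with parameter $m$. Since $\|f^{(m)}\|_2^2\le2^m\sqrt\ell\,\|f^{(m)}\|_1$, we get projections $e_m$ with
\[
\phi(e_0^\perp)\lesssim\|f^{(0)}\|_2^2,\qquad \phi(e_m^\perp)\lesssim m^3\sqrt\ell\,\|f^{(m)}\|_1\quad(m\ge1).
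\]
The sum of these bounds is $O\big(\ell\,\phi(\psi(|f|/\sqrt\ell))\big)$. The projection $e=\bigwedge_me_m$ satisfies
\[
\|e\,S_Nf\,e\|_\infty\lesssim1+\sum_{m\ge1}m^{-2}\qquad(N<2^L).
\]
This is Proposition \ref{mod}.

\section{The proof of Theorem \ref{test}}\label{S4}

By Lemma \ref{dec}, we must estimate $\sum_P\phi(x_P\gamma_P)$. Put $\kappa_i=4^{-i}$ and $\sigma_i=2^{m-i}$. For each $P$, define
\begin{gather*}
u_P^i=\chi_{[0,\kappa_i]}(\delta_P),\qquad \pi_P^i=u_P^i-u_P^{i+1},\qquad \gamma_P^i=u_P^i\gamma_Pu_P^i\qquad(i\ge0),\\
x_P^i=x_P\,\chi_{[0,\sigma_i]}(|x_P|)\qquad(i\ge m).
\end{gather*}
Since $\delta_P\le1$ and $\|x_P\|_\infty\le\mu\le1$, we have $\gamma_P^0=\gamma_P$ and $x_P^m=x_P$. Also $\|\gamma_P^i\|_\infty\le\kappa_i\to0$. Telescoping gives
\[
\sum_P\phi(x_P\gamma_P)=\sum_{0\le i<m}H_i+\sum_{i\ge m}(F_i+G_i),
\]
where
\begin{gather*}
H_i=\sum_P\phi\big(x_P(\gamma_P^i-\gamma_P^{i+1})\big),\\
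F_i=\sum_P\phi\big(x_P^i(\gamma_P^i-\gamma_P^{i+1})\big),\qquad G_i=\sum_P\phi\big((x_P^i-x_P^{i+1})\gamma_P^{i+1}\big).
\end{gather*}

We record an estimate used for both $H_i$ and $F_i$. We have
\[
\gamma_P^i-\gamma_P^{i+1}=\pi_P^i\gamma_P^i+u_P^{i+1}\gamma_P^i\pi_P^i .
\]
Since $\kappa_i+\delta_P\le2\kappa_i$ on the range of $u_P^i$, Lemma \ref{three}(ii) gives $\sum_P\|\gamma_P^i\|_2^2\le32\kappa_i\|g\|_1$. By the Cauchy--Schwarz inequality, for any self-adjoint $y_P\in\mN$,
\begin{equation}\label{cs}
\Big|\sum_P\phi\big(y_P(\gamma_P^i-\gamma_P^{i+1})\big)\Big|\lesssim\Big(\sum_P\|y_P\pi_P^i\|_2^2\Big)^{1/2}\big(\kappa_i\|g\|_1\big)^{1/2}.
\end{equation}

\subsection{Estimate for the high densities}

Let $i<m$. Since $\pi_P^i\le\chi_{(\kappa_{i+1},\infty)}(\delta_P)$, Lemma \ref{three}(iii) and \eqref{cs} yield
\[
|H_i|\lesssim\big(\ell\mu^2\kappa_i^{-1}\|g\|_1\big)^{1/2}\big(\kappa_i\|g\|_1\big)^{1/2}=\mu\sqrt\ell\,\|g\|_1 .
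\]
There are $m$ such terms, and $m\mu\sqrt\ell\le1$. Hence $\sum_{i<m}|H_i|\lesssim\|g\|_1$.

\subsection{Estimate for the low densities}

Let $i\ge m$, and write
\[
a_P=\theta(x_P^2/\sigma_i^2),\qquad b_P=\theta(\delta_P/\kappa_i),\qquad B_i=\sigma_i^{-2}\|f\|_2^2+\kappa_i^{-1}\|g\|_1 .
\]
Lemma \ref{three}(i) says that $\sum_P\phi(a_Pb_P)\le B_i$. We have $\theta(s)\ge s/2$ on $[0,1]$, and $\theta(s)\ge1/5$ for $s\ge1/4$. So functional calculus gives
\begin{gather*}
(x_P^i)^2\le2\sigma_i^2a_P,\qquad |x_P^i-x_P^{i+1}|\le5\sigma_ia_P,\\
\pi_P^i\le5b_P,\qquad \pm\gamma_P^{i+1}\le\delta_Pu_P^{i+1}\le2\kappa_ib_P .
\end{gather*}
The first and third inequalities give $\sum_P\|x_P^i\pi_P^i\|_2^2\le10\sigma_i^2B_i$. Since $\kappa_i\|g\|_1\le\kappa_i^2B_i$, it follows from \eqref{cs} that $|F_i|\lesssim\sigma_i\kappa_iB_i$.

If $y,z$ are self-adjoint and $\pm z\le b$, then $|\phi(yz)|\le\phi(|y|b)$. So the second and fourth inequalities give $|G_i|\le10\sigma_i\kappa_iB_i$. Finally,
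\[
\sum_{i\ge m}\sigma_i\kappa_iB_i=\sum_{i\ge m}\big(2^{-i-m}\|f\|_2^2+2^{m-i}\|g\|_1\big)=2\cdot4^{-m}\|f\|_2^2+2\|g\|_1 .
\]
This completes the proof of Theorem \ref{test}, and hence of all the upper bounds. \qed

\section{The proofs of the lower bounds}\label{S5}

\subsection{A matrix example}

Let $n$ be a power of $2$, and let $s\ge0$ be an integer. Equip $\Mat_n$ with its normalized trace and its matrix units $e_{ik}$, $0\le i,k<n$. Let $(h_{ik})$ be a Hadamard matrix of order $n$, that is, a matrix with entries $\pm1$ and orthogonal columns. Set
\[
A_k=2^{s+n+1+k}\quad(0\le k\le n),\qquad N_k=A_k+\sum_{i:\,h_{ik}=1}2^{s+i}\quad(0\le k<n).
\]
Thus the binary digits of $N_k$ record the $k$-th column of $(h_{ik})$, and $A_k\le N_k<\frac32A_k$. Define
\[
F=\frac1{\sqrt n}\sum_{i,k}r_{s+i}\,w_{N_k}\,e_{ik},\qquad U=\frac1{\sqrt n}\sum_{i,k}h_{ik}\,r_{s+i}\,w_{N_k}\,e_{ik}.
\]

\begin{lemma}\label{ex}
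\begin{enumerate}[(i)]
\item At each point, $|F|$ is $\sqrt n$ times a projection of rank one, and $U$ is unitary. In particular, $\|F\|_p=n^{1/2-1/p}$.
\item The Walsh spectrum of $F$ lies in $[A_0,A_n)$, and for $0\le k<n$,
\[
2S_{N_k}F-S_{A_k}F-S_{A_{k+1}}F=Ue_{kk}.
\]
\item Let $\mN$ be a von Neumann algebra with a normal faithful tracial state $\phi$, containing $L_\infty[0,1)\otimes\Mat_n$ unitally and with the same trace. Put $\mK(z)=\sum_kUe_{kk}\,z\,e_{kk}U^*$. For every projection $e\in\mN$,
\[
\max_k\|e\,Ue_{kk}\,e\|_\infty\ge\phi\big(e\,\mK(e)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The matrix $\sqrt n\,F$ is a column of signs multiplied by a row of signs. The matrix $U$ is $n^{-1/2}(h_{ik})$ multiplied on both sides by diagonal matrices of signs.

(ii) The $(i,k)$ entry of $F$ is a multiple of one Walsh function. Its index is obtained from $N_k$ by changing the digit in position $s+i$. This index lies in $[A_k,A_{k+1})$, and it is smaller than $N_k$ exactly when $h_{ik}=1$. So $2S_{N_k}-S_{A_k}-S_{A_{k+1}}$ multiplies the $(i,k)$ entry by $h_{ik}$, and it annihilates all other columns.

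(iii) We have $\phi(e\,\mK(e))=\sum_k\phi\big((e\,Ue_{kk}\,e)\,e_{kk}U^*\big)$ and $\|e_{kk}U^*\|_1=1/n$.
\end{proof}

The map $\mK$ is a conditional expectation followed by a unitary conjugation. So it is positive, unital, trace preserving and contractive on $L_2$.

\begin{proof}[Proof of the lower bound in Theorem \ref{T1}]
Constant functions show that $C_p(\Mat_d,L)\ge1$, so we may assume $L\ge4$. Let $n$ be the largest power of $2$ with $n\le d$ and $2n+2\le L$. Then $n\approx\min\{d,L\}$.

If $\pi$ is a projection, then $\phi(\pi-e\wedge\pi)\le\phi(e^\perp)$ for every projection $e$. Hence passing to a corner does not increase the weak type constant. Rescaling the trace does not change it. It therefore suffices to bound $C=C_p(\Mat_n,L)$ from below, using the normalized trace.

Take $F$ as above with $s=0$, and note that $A_n<2^L$. Let $\lambda=5C\|F\|_p$. There is a projection $e$ with $\phi(e^\perp)\le1/4$ and $\|e\,S_NF\,e\|_\infty\le\lambda$ for all $N<2^L$. By Lemma \ref{ex},
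\[
4\lambda\ge\phi\big(e\,\mK(e)\big)\ge\phi(e)-\phi\big(\mK(e^\perp)\big)\ge\tfrac12 .
\]
Thus $C\gtrsim\|F\|_p^{-1}=n^{1/p-1/2}$.
\end{proof}

\subsection{Divergent series}

Let $n_1,n_2,\dots$ be powers of $2$, each at least $2$, and realize $\mR$ as $\bar\bigotimes_l\Mat_{n_l}$. Put $s_1=0$ and $s_{l+1}=s_l+2n_l+1$. Let $F_l$, $U_l$, $\mK_l$, $A_k^l$, $N_k^l$ and $e_{kk}^l$ be the objects above, built with parameters $(n_l,s_l)$ in the $l$-th tensor factor. The $F_l$ have successive disjoint spectra. The integers $N_k^l$, arranged in increasing order, form a lacunary sequence with ratio at least $4/3$.

\begin{lemma}\label{sum}
Let $c_l\to\infty$ be positive numbers with $\sum_lc_l\|F_l\|_1<\infty$, and let $f=\sum_lc_lF_l$. For every nonzero projection $e\in\mN$,
\[
\liminf_{l\to\infty}\ c_l^{-1}\max_k\big\|e\,S_{N_k^l}f\,e\big\|_\infty>0 .
\]
\end{lemma}

\begin{proof}
Write $f$ as a linear combination of four positive elements of $L_1(\mN)$, and apply Lemma \ref{cuc} to each of them with $\mu$ large. This gives a projection $e'$ with $\phi(1-e')<\phi(e)$ and $\sup_n\|e'E_n(f)e'\|_\infty<\infty$. Then $e\wedge e'\neq0$. Replacing $e$ by $e\wedge e'$, we may assume that
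\[
B=\sup_n\|e\,S_{2^n}f\,e\|_\infty<\infty .
\]
The operator $2S_{N_k^l}-S_{A_k^l}-S_{A_{k+1}^l}$ annihilates $F_{l'}$ for $l'\ne l$. So Lemma \ref{ex} gives
\begin{equation}\label{low}
2\max_k\big\|e\,S_{N_k^l}f\,e\big\|_\infty+2B\ge c_l\,\phi\big(e\,\mK_l(e)\big).
\end{equation}

Let $z_l$ be the conditional expectation of $e$ onto the algebra generated by the $r_n$ with $n<s_l$ and the first $l-1$ tensor factors. Then $z_l\to e$ in $L_2(\mN)$. Since $z_l$ commutes with $U_l$ and with every $e_{kk}^l$, we have $\mK_l(z_l)=z_l$. Hence
\[
\|\mK_l(e)-e\|_2\le2\|e-z_l\|_2\to0,
\]
and $\phi(e\,\mK_l(e))\to\phi(e)>0$. The lemma now follows from \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Choose $n_l$ inductively so large that $n_l>s_l$, that $n_l^\alpha\ge4^l$, and that $\epsilon_N\le4^{-l}$ for all $N\ge2^{n_l}$. Let $c_l=2^{-l}n_l^{\alpha}$. Then $c_l\to\infty$ and $c_l\|F_l\|_p=2^{-l}$, so $f\in L_p(\mN)$.

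For $N=N_k^l$ we have $2^{n_l}\le N\le2^{3n_l}$. Therefore $\epsilon_N(\log N)^\alpha\lesssim2^{-l}c_l$, and Lemma \ref{sum} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}(ii)]
For each $l$, put $b_l=l2^l$. By the hypothesis, there is $t_l\ge2b_l$ with $\Phi(t_l)\le t_l^2/(2b_l^2)$. Let $n_l$ be the power of $2$ such that $b_l\sqrt{n_l}\le t_l<b_l\sqrt{2n_l}$. By Lemma \ref{ex}(i),
\[
\phi\big(\Phi(b_l|F_l|)\big)=n_l^{-1}\Phi(b_l\sqrt{n_l})\le n_l^{-1}\Phi(t_l)\le1 .
\]
So the Luxemburg norm of $lF_l$ is at most $2^{-l}$. The series $f=\sum_llF_l$ thus converges absolutely in $L_\Phi(\mN)$, and hence in $L_1(\mN)$. Now apply Lemma \ref{sum} with $c_l=l$.
\end{proof}

\begin{remark}\label{ext}
Theorem \ref{T3}(ii) holds for every Vilenkin system, bounded or not. Suppose that the $i$-th coordinate group has order $m_i$, and let $r_i$ be its generating character. Take $A_k=m_0m_1\cdots m_{s+n+k}$. Obtain $N_k$ from $A_k$ by placing the digit $m_{s+i}-1$ in position $s+i$ whenever $h_{ik}=1$. Multiplication by $r_{s+i}$ changes that digit from $m_{s+i}-1$ to $0$, or from $0$ to $1$. So Lemma \ref{ex} remains valid, and the rest of the proof is unchanged.

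The same holds, with scalar Fourier coefficients, for the Walsh system of $\mR=\bar\bigotimes\Mat_2$. This system consists of tensor products of Pauli matrices, ordered by their base $4$ digits, with the digit $0$ for the identity and $1$ for $\operatorname{diag}(1,-1)$. Give the $l$-th block $\log_2n_l$ consecutive factors to carry $\Mat_{n_l}$. Follow them by $2n_l+1$ factors in which $\operatorname{diag}(1,-1)$ represents the Rademacher functions. Read the digits of $A_k$ and $N_k$ in base $4$ at these last positions. The corresponding partial sums do not split the factors carrying $\Mat_{n_l}$, so the computation is the same.
\end{remark}

\begin{remark}\label{trig}
Lemma \ref{ex} uses the fact that multiplication by one character raises some Walsh indices and lowers others. The order of the trigonometric frequencies is translation invariant, so the same construction produces only triangular sign patterns there. Our results therefore do not decide the noncommutative Carleson--Hunt problem on the circle for $p<2$. They do show that no argument which applies equally to the Walsh system can give a positive answer to it.
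\end{remark}

\appendix
\section{Noncommutative $L_p$ spaces}\label{app}

\subsection{Noncommutative maximal norms}

We refer to \cite{PX} for the spaces $L_p(\mN)$, with norm $\|x\|_p=\phi(|x|^p)^{1/p}$. A Young function is an increasing convex function $\Phi$ on $[0,\infty)$ with $\Phi(0)=0$. The Orlicz space $L_\Phi(\mN)$ is a Banach space for the Luxemburg norm $\inf\{c>0:\phi(\Phi(|x|/c))\le1\}$. When $\phi$ is finite, it embeds continuously in $L_1(\mN)$.

For a family $(x_N)$ in $L_p(\mN)$,
\[
\|(x_N)\|_{\Lambda_{p,\infty}(\mN;\ell_\infty)}=\sup_{\lambda>0}\ \lambda\inf\Big\{\phi(e^\perp)^{1/p}:\ \sup_N\|ex_Ne\|_\infty\le\lambda\Big\},
\]
where $e$ runs over the projections of $\mN$. A family of maps is of weak type $(p,p)$ if it sends $L_p(\mN)$ boundedly into this space. We say that $x_N\to x$ b.a.u.\ if, for every $\epsilon>0$, there is a projection $e$ with $\phi(e^\perp)<\epsilon$ and $\|e(x_N-x)e\|_\infty\to0$.

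\subsection{The logarithmic energy}

In this subsection and the next, $\phi$ is finite.

\begin{lemma}\label{log}
Let $A,B\in\mN$ be positive.
\begin{enumerate}[(i)]
\item Let $D\in\mN$ be self-adjoint with $A+D\ge0$, and let $Z=(1+A)^{-1/2}D(1+A)^{-1/2}$. Then
\[
\mL(A+D)=\mL(A)+\phi\big(\log(1+Z)\big)\le\mL(A)+\phi\big((1+A)^{-1}D\big).
\]
\item $\mL$ is increasing, $\mL(A)\le\mL(E_nA)$, and $\mL(eAe)\le\mL(A)$ for every projection $e$.
\item $\mL(A+B)\le\mL(A)+\mL(B)-\phi\big(\theta(A)\theta(B)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functions $\mL(A+tD)$ and $\mL(A)+\phi(\log(1+tZ))$ agree at $t=0$. On $[0,1]$ they have the same derivative,
\[
\phi\big((1+A+tD)^{-1}D\big)=\phi\big((1+tZ)^{-1}Z\big).
\]
The inequality follows from $\log(1+s)\le s$.

(ii) The first claim follows from (i), since $D\ge0$ implies $Z\ge0$. For the second, apply (i) at $E_nA$ with $D=A-E_nA$. For the third, use the identity $\mL(XX^*)=\mL(X^*X)$ to get $\mL(eAe)=\mL(A^{1/2}eA^{1/2})\le\mL(A)$.

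(iii) By (i) and the same identity,
\[
\mL(A+B)-\mL(A)=\mL\big(B^{1/2}(1+A)^{-1}B^{1/2}\big)=\mL\big(B-B^{1/2}\theta(A)B^{1/2}\big).
\]
By the inequality in (i), the right side is at most $\mL(B)-\phi(\theta(A)\theta(B))$.
\end{proof}

\subsection{Duality}

The following is a standard form of the duality between the $\ell_\infty$-valued and $\ell_1$-valued spaces of \cite{Jun}.

\begin{lemma}\label{dual}
Let $\mathcal A$ be a von Neumann algebra with a finite normal faithful trace $\phi$. Let $z_1,\dots,z_K\in\mathcal A$ be self-adjoint, and let $B>0$. Suppose that $\sum_i\phi(g_iz_i)\le B$ whenever $g_i\ge0$ and $\sum_ig_i\le1$. Then there is a positive $v\in L_1(\mathcal A)$ with $\phi(v)\le2B$ and $z_i\le v$ for all $i$.
\end{lemma}

\begin{proof}
For $K$-tuples $y$ of self-adjoint elements of $L_1(\mathcal A)$, put
\[
\rho(y)=\inf\{\phi(v):v\ge0,\ v\ge y_i\text{ for all }i\}.
\]
This functional is sublinear, and $\rho(y)\le\sum_i\|y_i\|_1$. By the Hahn--Banach theorem, there are self-adjoint $g_i\in\mathcal A$ such that $\sum_i\phi(g_iy_i)\le\rho(y)$ for all $y$, with equality at $y=(z_i)$.

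Let $a\in L_1(\mathcal A)$ be positive. The tuple with $-a$ in position $i$ and zeros elsewhere has $\rho=0$, so $g_i\ge0$. The tuple $(a,\dots,a)$ has $\rho=\phi(a)$, so $\sum_ig_i\le1$. Hence $\rho((z_i))\le B$, which proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bil} P. Billard, \emph{Sur la convergence presque partout des s\'eries de Fourier--Walsh des fonctions de l'espace $L^2(0,1)$}, Studia Math. 28 (1967).

\bibitem{CCP} L. Cadilhac, J. M. Conde-Alonso and J. Parcet, \emph{Spectral multipliers in group algebras and noncommutative Calder\'on--Zygmund theory}, J. Math. Pures Appl. 163 (2022).

\bibitem{CLW} J. Cao, W. Li and L. Wu, \emph{Weak type $(1,1)$ estimates for noncommutative rough singular integrals}, arXiv:2610.15633.

\bibitem{CH} D. Chen and G. Hong, \emph{Vector-valued Littlewood--Paley--Rubio de Francia inequalities on Vilenkin systems}, arXiv:2609.34689.

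\bibitem{CXY} Z. Chen, Q. Xu and Z. Yin, \emph{Harmonic analysis on quantum tori}, Comm. Math. Phys. 322 (2013).

\bibitem{CPSW} P. Cl\'ement, B. de Pagter, F. Sukochev and H. Witvliet, \emph{Schauder decompositions and multiplier theorems}, Studia Math. 138 (2000).

\bibitem{Cuc} I. Cuculescu, \emph{Martingales on von Neumann algebras}, J. Multivariate Anal. 1 (1971).

\bibitem{HLX} G. Hong, X. Lai and B. Xu, \emph{Maximal singular integral operators acting on noncommutative $L_p$-spaces}, Math. Ann. 386 (2023).

\bibitem{HR} G. Hong and \'E. Ricard, \emph{Failure of almost uniformly convergence for noncommutative martingales}, Probab. Theory Related Fields (2024).

\bibitem{HWWX} G. Hong, L. Wang, X. Wang and B. Xu, \emph{Noncommutative maximal weak type $(1,1)$ estimates for convolution operators under $L_1$-H\"ormander conditions}, arXiv:2610.25761.

\bibitem{HWWX2} G. Hong, L. Wang, X. Wang and B. Xu, \emph{A noncommutative weak $L_1$-estimate for rough singular integrals}, arXiv:2610.25339.

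\bibitem{HWW} G. Hong, S. Wang and X. Wang, \emph{Pointwise convergence of noncommutative Fourier series}, Mem. Amer. Math. Soc.; arXiv:1908.00240.

\bibitem{HZ} G. Hong and T. Zhao, \emph{The weak type $(1,1)$ estimate of Dirichlet means for unbounded noncommutative Vilenkin systems}, arXiv:2609.30779.

\bibitem{HL} T. Hyt\"onen and M. Lacey, \emph{Pointwise convergence of Walsh--Fourier series of vector-valued functions}, Math. Res. Lett. 25 (2018).

\bibitem{JLZZ} Y. Jiao, S. Luo, T. Zhao and D. Zhou, \emph{Almost uniform convergence for noncommutative Vilenkin--Fourier series}, arXiv:2506.14431.

\bibitem{Jun} M. Junge, \emph{Doob's inequality for non-commutative martingales}, J. Reine Angew. Math. 549 (2002).

\bibitem{Lai} X. Lai, \emph{Weak type $(1,1)$ boundedness of noncommutative singular integral operators with rough kernels}, arXiv:2609.38671.

\bibitem{LX} X. Lai and L. Xu, \emph{Noncommutative weak type $(1,1)$ estimates for Calder\'on--Zygmund operators with a class of $L_1$-integral conditions}, arXiv preprint, December 2025.

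\bibitem{OA} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point} and \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprints, 2026, github.com/openai/math.

\bibitem{Par} J. Parcet, \emph{Pseudo-localization of singular integrals and noncommutative Calder\'on--Zygmund theory}, J. Funct. Anal. 256 (2009).

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.

\bibitem{Sj} P. Sj\"olin, \emph{An inequality of Paley and convergence a.e.\ of Walsh--Fourier series}, Ark. Mat. 7 (1969).

\bibitem{Thi} C. Thiele, \emph{Wave Packet Analysis}, CBMS Regional Conference Series in Mathematics 105, Amer. Math. Soc., 2006.

\end{thebibliography}

\end{document}
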